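\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newtheorem{nota}[thm]{Notation}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
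\newcommand{\OO}{\mathcal{O}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}

\title[The fibres of Mishchenko-Fomenko systems]{Rational curves on the flag variety and the fibres of Mishchenko-Fomenko systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mishchenko and Fomenko attached an integrable system to each regular element $a$ of a complex semisimple Lie algebra. The Gelfand-Zeitlin system is a limit of these systems. In this paper, we determine the irreducible components of every fibre of the moment map, in every Lie type, when $a$ is regular semisimple. The components of the nilfibre are indexed by the weights of the representation $V_\rho$ of the Langlands dual group. The components of any other fibre are indexed by the restrictions of these weights to a subgroup of the dual torus determined by monodromy, and all fibres are reduced. For $\fsl(n,\C)$ we also describe the nilfibre for an arbitrary regular $a$. As a consequence, the components of the variety of pencils of nilpotent $n\times n$ matrices are indexed by the score sequences of tournaments with $n$ players.
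\end{abstract}

\maketitle

\section{Introduction}

In \cite{KW}, Kostant and Wallach used the characteristic polynomials of the upper left corners of a matrix to define the complex Gelfand-Zeitlin integrable system on $\fgl(n+1,\C)$. Colarusso and Evens \cite{CE} showed that the strongly regular part of its nilfibre has $2^n$ irreducible components, each open in the nilradical of a Borel subalgebra. They also proposed studying the other fibres by means of the flag variety. The Gelfand-Zeitlin construction depends on a special chain of subalgebras, and already for the orthogonal Lie algebras its nilfibre has no strongly regular points \cite{CE2}.

The integrable systems which play the same role for an arbitrary semisimple Lie algebra $\fg$ are those of Mishchenko and Fomenko \cite{MF}. There is one for each regular element $a\in\fg$, and Vinberg \cite{V} showed that the Gelfand-Zeitlin system is a limit of such systems with $a$ diagonal. The moment map $F_a$ is known to be flat \cite{PY, M}, but its irreducible components are known only in part. Charbonnel and Moreau \cite{CM} studied the closely related nilpotent bicone and gave a lower bound for its number of components. Crooks and R\"oser \cite{CR} constructed components from parabolic subalgebras. They reduced the enumeration of the components of $F_a^{-1}(0)$ to that of the components which lie in no proper parabolic subalgebra containing $a$, and these were left undetermined.

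In this paper, we find all components of all fibres of $F_a$ when $a$ is regular semisimple. Our method is to attach a rational curve on the flag variety to each point of the nilfibre. The degree of this curve labels the component, and the labels which occur are the weights of a representation of the Langlands dual group.

In more detail, let $G$ be the adjoint group of $\fg$, let $\ft\subset\fb$ be a Cartan and a Borel subalgebra, and let $\B$ be the flag variety. Let $\chi=(p_1,\dots,p_r)$ be a system of homogeneous generators of $\C[\fg]^G$. Then $F_a(x)$ is the list of nonconstant coefficients of the polynomials $p_j(x+ta)$ in the variable $t$, so the nilfibre is
\[
\F(a):=F_a^{-1}(0)=\{x\in\fg:\ \chi(x+ta)=\chi(ta)\mbox{ for all }t\in\C\}.
\]
Let $a\in\ft$ be regular. For each $x\in\F(a)$ there is a unique morphism $\gamma_x:\PP^1\to\B$ such that $x+ta\in\gamma_x(t)$ for all $t\in\C$ and $\gamma_x(\infty)=\fb$. Its degree $\beta(x)$ is a sum of positive coroots. We put $\mu(x)=\rho-\beta(x)$, where $\rho$ is half the sum of the positive coroots. Let $\hat G$ be the Langlands dual group, with maximal torus $\hat T$. Let $\Pi$ be the set of weights of the irreducible representation $V_\rho$ of $\hat G$ with highest weight $\rho$.

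\begin{thm}\label{thm:intro1}(Theorem \ref{thm:nilfibre} and Corollary \ref{cor:parabolic})
Let $a\in\ft$ be regular. The set $\{x\in\F(a):\mu(x)=\mu\}$ is nonempty if and only if $\mu\in\Pi$, and it is then irreducible. If $C_\mu$ denotes its closure, the irreducible component decomposition of the nilfibre is
\[
\F(a)=\bigcup_{\mu\in\Pi}C_\mu .
\]
The components $C_{w\rho}$, for $w$ in the Weyl group $W$, are the nilradicals of the Borel subalgebras containing $\ft$. The components which lie in no proper parabolic subalgebra containing $a$ are the $C_\mu$ with $\mu$ in the interior of the convex hull of $\Pi$.
\end{thm}

Thus the nilfibre has $7$, $12$ and $31$ components in types $A_2$, $B_2$ and $G_2$. For $\fsl(n,\C)$, the number of components is the number of forests on $n$ labelled vertices.

Now let $c$ be any value of $F_a$ and let $F_a(x)=c$. The solutions $\lambda\in\ft$ of $\chi(\lambda)=\chi(x+ta)$ form a branched $W$-covering of the $t$-line, with a marked sheet $\lambda\sim ta$ near $\infty$. Let $W_c\subset W$ be its monodromy group.

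\begin{thm}\label{thm:intro2}(Theorem \ref{thm:allfibres})
Let $a\in\ft$ be regular. Every fibre $F_a^{-1}(c)$ is reduced, and its irreducible components are in bijection with the distinct characters of the group $\hat T^{W_c}$ which occur in $V_\rho$. In particular, $F_a^{-1}(c)$ is irreducible if and only if $\hat T^{W_c}$ is the centre of $\hat G$.
\end{thm}

The group $\hat T^{W_c}$ may be finite and still larger than the centre. This produces reducible fibres which are not explained by any parabolic subalgebra (Example \ref{ex:so5}).

The proof of Theorem \ref{thm:intro1} passes through elements $a$ which are regular but not semisimple, and it gives information about them as well. The \emph{nilpotent bicone} $\N_2$ is the variety of pairs in $\fg\times\fg$ whose span consists of nilpotent elements.

\begin{thm}\label{thm:intro3}(Corollary \ref{cor:components}, Theorems \ref{thm:typeA} and \ref{thm:bicone})
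Let $a\in\fg$ be regular, and let $W_L$ be the Weyl group of the centralizer of its semisimple part. The set of components of $\F(a)$ embeds in $\Pi/W_L$, and the set of components of $\N_2$ embeds in $\Pi/W$. For $\fg=\fsl(n,\C)$, both embeddings are bijections. In particular, the components of the variety of pencils of nilpotent $n\times n$ matrices correspond to the score sequences of tournaments with $n$ players.
\end{thm}

We expect the embeddings in Theorem \ref{thm:intro3} to be bijective in every type. When $a$ is not semisimple, we prove this only in type $A$.

\begin{rem}
A pencil $x+ta$ is a Higgs field on the trivial bundle over $\PP^1$. This point of view is classical (see \cite{Be}), and we borrow several ideas from the theory of the Hitchin fibration. Sorting Higgs fields by Borel reductions is familiar from work of Laumon and Ginzburg on the global nilpotent cone \cite{La, Gi}. The action of the regular centralizers is due to Donagi and Gaitsgory \cite{DG} and Ng\^o \cite{Ngo}, and the group of coinvariants in Section \ref{s:fibres} is the component group of \cite{Ngo}, Section 4.10. A Hitchin fibre may have infinitely many components, and our main task is to decide which of them contain a trivial bundle.

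The closest earlier result that we know is due to Izosimov \cite{Iz}. For matrix polynomials with a nodal spectral curve, he indexed the components by the lattice points of a graphical zonotope. Corollary \ref{cor:forests} gives the same count for pencils with no condition on the singularities. The nilfibre is also related to the affine Springer fibre of $ta$, and torus fixed points on components of such fibres were studied in type $A$ by Boixeda Alvarez \cite{BA}. We do not use affine Springer fibres here.
\end{rem}

The paper is organized as follows. Section \ref{s:background} fixes notation and recalls results of Kostant and Bolsinov. In Section \ref{s:curves}, we show that the weight $\mu(x)$ separates the components of the nilfibre. In Section \ref{s:components}, we determine which weights occur and prove Theorem \ref{thm:intro1}. Theorem \ref{thm:intro2} is proved in Section \ref{s:fibres}, and Section \ref{s:pencils} completes the proof of Theorem \ref{thm:intro3}.

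\section{Notation and results of Kostant and Bolsinov}\label{s:background}

Let $T\subset B\subset G$ correspond to $\ft\subset\fb\subset\fg$. Put $\fn=[\fb,\fb]$ and $N=\dim\fn$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, $s_i$ the simple reflections, and $\varpi_i$ the fundamental weights. Choose $\fsl(2)$-triples $(e_i,\alpha_i^\vee,f_i)$ and set $e=\sum_ie_i$.

Let $\Lambda$ be the cocharacter lattice of $T$, which is the character lattice of $\hat T$, and let $Q\subset\Lambda$ be the coroot lattice. We write $\mu\le\nu$ if $\nu-\mu$ is a sum of positive coroots. Recall that
\begin{equation}\label{eq:Pi}
\Pi=\Big\{\tfrac12\sum_{\alpha>0}\pm\alpha^\vee\Big\}=\{\mu\in\rho+Q:\ w\mu\le\rho\mbox{ for all }w\in W\}.
\end{equation}

\begin{lem}\label{lem:saturated}(\cite{Hu}, Section 13.4)
Let $S\subset\Pi$ be $W$-stable and contain $\rho$. Suppose that $\mu-k\alpha_i^\vee\in S$ whenever $\mu\in S$ and $0\le k\le\langle\alpha_i,\mu\rangle$. Then $S=\Pi$.
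\end{lem}

For any Borel subalgebra $\fb'$, the quotient $\fb'/[\fb',\fb']$ is canonically $\ft$. We call the image of $y\in\fb'$ in $\ft$ its \emph{Cartan part}. Let $d_j=\deg p_j$. For $z\in\C^\times$, let $z$ act on $\C^r$ with weights $d_j$, so that $\chi(zy)=z\cdot\chi(y)$. We use the following standard facts, which go back to Kostant \cite{K} (see also \cite{Ngo}, Chapters 1 and 2).

\begin{thm}\label{thm:kostant}
\noindent (1) An element $y\in\fg$ is regular if and only if $d\chi$ is surjective at $y$. The regular elements in a fibre of $\chi$ form one $G$-orbit. Their centralizers in $G$ are connected and form a smooth commutative group scheme over the regular set.

\noindent (2) If $y$ is regular, $h\in\ft$ and $\chi(y)=\chi(h)$, there is a unique Borel subalgebra containing $y$ with Cartan part $h$. It depends algebraically on $(y,h)$ and is stable under the centralizer of $y$.

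\noindent (3) If $y\in\fb$ is regular, then $[\fb,y]=\fn$. The regular elements of $h+\fn$ form one $B$-orbit, and this orbit contains $h+e$.

\noindent (4) There is a section $\mathsf{s}:\C^r\to\fg$ of $\chi$, with regular values, such that $\mathsf{s}(z\cdot u)=z\,\Ad(\rho(z)^{-1})\,\mathsf{s}(u)$.
\end{thm}

For regular $a\in\fg$, write
\[
p_j(x+ta)=p_j(a)t^{d_j}+\sum_{k=0}^{d_j-1}p_{j,k}(x)t^k,\qquad F_a=(p_{j,k}):\fg\to\C^{N+r}.
\]

\begin{nota}
A \emph{Higgs bundle} is a pair $(E,\phi)$, where $E$ is a $G$-bundle or a $B$-bundle on $\PP^1$ and $\phi$ is a section of the adjoint bundle twisted by $\OO(1)$. We trivialize $\OO(1)$ by the section $1$ over $\C$ and by the section $t$ near $\infty$. Thus a pencil $x+ta$ is a Higgs field on the trivial bundle with value $a$ at $\infty$. We write $\fg_E$, $\fb_E$, $\fn_E$ for associated vector bundles.
\end{nota}

By Grothendieck's theorem, a $G$-bundle $E$ on $\PP^1$ is trivial if and only if $H^0(\fg_E(-1))=0$. Hence, in an algebraic or holomorphic family, the nontrivial bundles form a closed algebraic or analytic subset. Near a trivial member, the family is itself trivial.

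We call $x$ \emph{strongly regular} if $dF_a$ is surjective at $x$, and we denote the set of such $x$ by $\fg_{sreg}$.

\begin{prop}\label{prop:bolsinov}(Bolsinov \cite{Bo})
An element $x$ is strongly regular if and only if $x+ta$ is regular for every $t\in\C$.
\end{prop}

\begin{proof}
Necessity follows from (1) of Theorem \ref{thm:kostant}. If every $x+ta$ is regular, the sequence
\[
\fg\otimes\OO(-1)\xrightarrow{\ \ad(x+ta)\ }\fg\otimes\OO\xrightarrow{\ d\chi\ }\bigoplus_j\OO(d_j-1)\longrightarrow0
\]
is exact on $\PP^1$. The kernel of $d\chi$ is a quotient of $\fg\otimes\OO(-1)$, so its $H^1$ vanishes. Therefore $d\chi$ is surjective on global sections, and this map of sections is $dF_a(x)$.
\end{proof}

\section{The nilfibre and rational curves on the flag variety}\label{s:curves}

In this section, $a$ is any regular element, and $h\in\ft$ satisfies $\chi(h)=\chi(a)$. We divide $\F(a)$ into pieces according to the degree of a curve on $\B$, and we show that for a suitable choice of $h$ the closures of the nonempty pieces are the irreducible components.

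\subsection{The weight of a point of the nilfibre}

The \emph{degree} of a $B$-bundle $E$ is the element $\deg E\in\Lambda$ such that the line bundle attached to a root $\alpha$ has degree $\langle\alpha,\deg E\rangle$. A morphism $\gamma:\PP^1\to\B$ defines a $B$-reduction $E_\gamma$ of the trivial bundle, and $\deg E_\gamma=-\beta(\gamma)$ with $\beta(\gamma)\ge0$. Here $\langle\varpi_k,\beta(\gamma)\rangle$ is the degree of the composite of $\gamma$ with the map from $\B$ to the projective space of the $k$th fundamental representation.

Let $x\in\F(a)$. The pencil $x+ta$ is regular at $\infty$, hence at all but finitely many points. By (2) of Theorem \ref{thm:kostant} and the properness of $\B$, there is a unique morphism $\gamma_x:\PP^1\to\B$ such that $\gamma_x(t)$ contains $x+ta$ with Cartan part $th$ for all $t$. We define the \emph{weight} of $x$ by
\[
\mu_h(x)=\rho-\beta(\gamma_x).
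\]
The weight is unchanged if we conjugate $x$ and $a$ simultaneously. By rescaling $t$, we see that it is also unchanged if we multiply $x$, or the pair $(a,h)$, by a nonzero scalar. Since $a$ is conjugate to $h+e$, it suffices to study the sets
\[
\F_\mu(h)=\{x\in\F(h+e):\mu_h(x)=\mu\},\qquad \Pi(h)=\{\mu:\F_\mu(h)\ne\emptyset\}.
\]
The curve $\gamma_0$ is constant, so $\rho\in\Pi(h)$.

Let $P_i\supset B$ be the minimal parabolic subgroup attached to $\alpha_i$. The $B$-reductions of a given $P_i$-bundle are the line subbundles $\ell$ of a rank two vector bundle $V$. Their degrees differ by multiples of $\alpha_i^\vee$, and the reduction $E$ given by $\ell$ satisfies
\begin{equation}\label{eq:rank2}
\langle\alpha_i,\deg E\rangle=2\deg\ell-\deg V.
\end{equation}

\begin{lem}\label{lem:reflection}
Suppose that $x\in\F(a)$ is a regular element of $\fg$ and that $\alpha_i(h)\ne0$. Then $\mu_{s_ih}(x)=s_i\mu_h(x)$.
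\end{lem}

\begin{proof}
Put $\mu=\mu_h(x)$ and $\mu'=\mu_{s_ih}(x)$. Consider the $P_i$-bundle induced by $\gamma_x$. The pencil induces a traceless Higgs field on the corresponding bundle $V$, with eigenvalues $\pm\frac12\alpha_i(h)t$. Its two eigenlines $\ell$ and $\ell'$ are the reductions attached to $h$ and $s_ih$, and they are distinct away from $t=0$. Near $0$, in a basis adapted to $\ell$, the Higgs field is
\[
\left[\begin{array}{cc}\frac12\alpha_i(h)t&\sigma(t)\\0&-\frac12\alpha_i(h)t\end{array}\right].
\]
Here $\sigma(0)\ne0$, because $x$ is regular nilpotent. Thus $\ell'$ is spanned by $(\sigma(t),-\alpha_i(h)t)$, and $\deg\ell+\deg\ell'=\deg V-1$. Since $\mu=\rho+\deg E_{\gamma_x}$, Equation (\ref{eq:rank2}) gives $\langle\alpha_i,\mu\rangle+\langle\alpha_i,\mu'\rangle=0$. As $\mu'-\mu$ is a multiple of $\alpha_i^\vee$, the lemma follows.
\end{proof}

\subsection{Analysis of the points of a given weight}

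It is convenient to drop the requirement that the $G$-bundle be trivial. Let $\Y_\mu$ be the algebraic stack of quadruples $(h,E,\iota,\phi)$, where
\begin{itemize}
\item $h\in\ft$, and $E$ is a $B$-bundle of degree $\mu-\rho$ with a trivialization $\iota$ at $\infty$;
\item $\phi\in H^0(\fb_E(1))$ has Cartan part $th$, and $\phi(\infty)=h+e$.
\end{itemize}
Let $\Y_\mu^\circ$ be the open substack on which the induced $G$-bundle is trivial. There $\iota$ extends uniquely to a trivialization of the $G$-bundle, so $\Y_\mu^\circ$ is a scheme of finite type which parametrizes triples $(h,\gamma_x,x)$. We denote the fibres over $h$ by $\Y_\mu(h)$ and $\Y_\mu^\circ(h)$. By the uniqueness of $\gamma_x$, the morphism $\Y^\circ_\mu(h)\to\fg$ is injective with image $\F_\mu(h)$.

\begin{prop}\label{prop:smooth}
The morphism $\Y_\mu\to\ft$ is smooth of relative dimension $N$. For each $h$, the points at which $\phi(0)$ is regular are dense in $\Y_\mu(h)$.
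\end{prop}

\begin{proof}
We use the standard deformation theory of Higgs bundles \cite{BR}. Let $D$ be the divisor $\infty$ or the divisor $0+\infty$. Consider deformations of $(E,\phi)$ for which the deformation of $h$ and the deformation of the restriction to $D$ are prescribed. They exist locally on $\PP^1$, and they are controlled by the complex
\[
K_D=\big[\fb_E(-D)\xrightarrow{\ \ad\phi\ }\fn_E(1)(-D)\big]
\]
in degrees $0$ and $1$. The obstruction lies in $\mathbb{H}^2(K_D)$, which is $H^1$ of the cokernel of $\ad\phi$. Since $\phi$ is generically regular, this cokernel is a torsion sheaf by (3) of Theorem \ref{thm:kostant}. Hence $\mathbb{H}^2(K_D)=0$.

Taking $D=\infty$, we see that $\Y_\mu\to\ft$ is smooth. By Riemann-Roch, its relative dimension is
\[
(\deg\fn_E+N)-\deg\fb_E=N,
\]
where the two terms are the Euler characteristics of $\fn_E$ and $\fb_E(-1)$. Taking $D=0+\infty$, we see that evaluation at $0$ is a smooth, hence open, morphism $\Y_\mu(h)\to[\fn/B]$. The regular elements are dense in $\fn$, which gives the second assertion.
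\end{proof}

We say that $h\in\ft$ is \emph{standard} if its centralizer $\fl$ is a standard Levi subalgebra. Every $W$-orbit in $\ft$ contains a standard element. Let $I(h)=\{i:\alpha_i(h)=0\}$. For $i\in I(h)$, the $\alpha_i$-component of $\phi$ is a well-defined section $\sigma_i$ of a line bundle of degree $\langle\alpha_i,\mu-\rho\rangle+1=\langle\alpha_i,\mu\rangle$, and $\sigma_i(\infty)=1$. We regard $\sigma_i$ as a monic polynomial of degree $\langle\alpha_i,\mu\rangle$.

\begin{prop}\label{prop:irreducible}
Let $h$ be standard. Then $\Y_\mu(h)$ is nonempty if and only if $\langle\alpha_i,\mu\rangle\ge0$ for all $i\in I(h)$. In that case it is irreducible, and the $\sigma_i$ take all possible values on it.
\end{prop}

\begin{proof}
The condition is necessary because $\sigma_i\ne0$. Put $e'=\sum_{i\in I(h)}e_i$. The element $h+e'$ is regular, so it is $B$-conjugate to $h+e$. Changing $\iota$, we may therefore require $\phi(\infty)=h+e'$. The points for which $E$ is induced from a $T$-bundle and
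\begin{equation}\label{eq:graded}
\phi=th+\sum_{i\in I(h)}\sigma_ie_i
\end{equation}
are parametrized by the affine space of monic polynomials $(\sigma_i)$. By Proposition \ref{prop:smooth}, it remains to join every point of $\Y_\mu(h)$ to one of these.

Choose $\xi\in\Lambda$ with $\langle\alpha_i,\xi\rangle=0$ for $i\in I(h)$ and $\langle\alpha_i,\xi\rangle>0$ otherwise. Conjugation by $\xi(z)$ extends to a family of homomorphisms $B\to B$ parametrized by $z\in\C$. These homomorphisms preserve Cartan parts and fix $h+e'$. Extending the structure group along them, we join any point to a point where $E$ is induced from $B\cap L$ and $\phi=th+\phi'$. Here $L$ is the Levi subgroup with Lie algebra $\fl$, and $\phi'$ takes values in $\fn\cap\fl$.

Next extend the structure group along conjugation by $\rho(z)$, and replace $\phi'$ by $z^{-1}\Ad(\rho(z))\phi'$. This family also extends to $z=0$ and fixes the value at $\infty$. At $z=0$ it has the form (\ref{eq:graded}).
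\end{proof}

\begin{cor}\label{cor:components}
\noindent (1) We have $\Pi(h)\subset\Pi$. If $\alpha_i(h)\neq0$, then $\Pi(s_ih)=s_i\Pi(h)$. For each $\mu$, the set $\{h:\mu\in\Pi(h)\}$ is open in $\ft$.

\noindent (2) The variety $\F(h+e)$ has pure dimension $N$, and regular elements of $\fg$ are dense in it.

\noindent (3) If $h$ is standard, the irreducible components of $\F(h+e)$ are the closures of the $\F_\mu(h)$ with $\mu\in\Pi(h)$, and these closures are distinct. Each such $\mu$ is dominant for $\fl$, so $\Pi(h)$ embeds in $\Pi/W_L$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:smooth}, the image of $\Y^\circ_\mu$ in $\ft$ is open. Moreover, each nonempty $\F_\mu(h)$ is constructible of pure dimension $N$, and its regular elements are dense. Lemma \ref{lem:reflection} now gives $\Pi(s_ih)=s_i\Pi(h)$ when $\alpha_i(h)\ne0$.

Suppose that $h$ is regular and $\mu\in\Pi(h)$. Then $w\mu\in\Pi(wh)$, so $w\mu\le\rho$ for all $w$. Hence $\mu\in\Pi$ by Equation (\ref{eq:Pi}). By openness, the same holds for every $h$. This proves (1).

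Thus $\F(h+e)$ is a finite disjoint union of the sets $\F_\mu(h)$, and (2) follows. If $h$ is standard, these sets are irreducible by Proposition \ref{prop:irreducible}. Disjoint irreducible constructible sets have distinct closures, which proves (3).
\end{proof}

Since $F_a$ is homogeneous, (2) recovers the known fact \cite{PY, M} that $F_a$ is flat and that its fibres are complete intersections of pure dimension $N$.

\section{Components of the nilfibre}\label{s:components}

We now show that $\Pi(h)=\Pi$ for regular $h$. The idea is to move $h$ to a wall and then move it off again. At the wall several components merge, and on leaving the wall we may choose any one of them.

Fix $i$. We say that $h_0\in\ft$ is \emph{generic in the $i$th wall} if $\pm\alpha_i$ are the only roots which vanish on $h_0$. Such an element is standard.

\begin{lem}\label{lem:specialize}
Let $h_\epsilon$, $\epsilon\in\C$, be a line in $\ft$, and suppose that $\mu\in\Pi(h_\epsilon)$ for some $\epsilon$.

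\noindent (1) If $h_0$ is regular, then $\mu\in\Pi(h_0)$.

\noindent (2) If $h_0$ is generic in the $i$th wall, then $\mu+j\alpha_i^\vee\in\Pi(h_0)$ for some integer $j\ge0$.
\end{lem}

\begin{proof}
Let $Z\subset\C\times\fg$ be the closure of $\{(\epsilon,x):x\in\F_\mu(h_\epsilon)\}$. By Proposition \ref{prop:smooth}, $Z$ has pure dimension $N+1$, and its components dominate $\C$. It is stable under scaling of $x$, so it contains $\C\times\{0\}$. Its fibre over $0$ is therefore a nonempty union of components of $\F(h_0+e)$. By Corollary \ref{cor:components}, this fibre contains a regular element $x_0$.

Choose $\epsilon_n\to0$ and $x_n\in\F_\mu(h_{\epsilon_n})$ with $x_n\to x_0$. Put $\gamma_n=\gamma_{x_n}$ and $\phi_0=x_0+t(h_0+e)$. If $t_n\to t$, then every limit point of $\gamma_n(t_n)$ is a Borel subalgebra which contains $\phi_0(t)$ with Cartan part $th_0$.

In case (1), $\phi_0$ is regular at every point of $\PP^1$, so this Borel subalgebra is unique. Hence $\gamma_n\to\gamma_{x_0}$ uniformly, and the degrees agree.

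In case (2), all such Borel subalgebras lie in a single fibre of $\B\to G/P_i$. For $t=0$ this holds because $x_0$ is regular. For $t\ne0$, conjugate the semisimple part of $\phi_0(t)$ to $th_0$, and note that the Borel subalgebras containing $th_0$ with Cartan part $th_0$ form the line $P_i/B$. So the images of the $\gamma_n$ in $G/P_i$ converge uniformly to the image of $\gamma_{x_0}$. It follows that $\mu_{h_0}(x_0)=\mu+j\alpha_i^\vee$ for some integer $j$.

Finally, $\gamma_n\to\gamma_{x_0}$ at all but finitely many points. In a fundamental representation, $\gamma_n$ is given by a vector of polynomials of fixed degree. After normalization, a subsequence of these vectors converges to a nonzero vector which represents $\gamma_{x_0}$, possibly with a common factor. Hence $\beta(\gamma_{x_0})\le\beta(\gamma_n)$, and $j\ge0$.
\end{proof}

By (1), the set $\Pi(h)$ is the same for all regular $h$. We denote it by $\Pi_{reg}$. The next proposition is the main step. Its proof is based on the familiar birational action of $s_i$ on the Grothendieck resolution.

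\begin{prop}\label{prop:branches}
Let $h_0$ be generic in the $i$th wall and let $\nu\in\Pi(h_0)$. Then $\nu-k\alpha_i^\vee\in\Pi_{reg}$ for $0\le k\le\langle\alpha_i,\nu\rangle$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:irreducible}, there is a point of $\Y_\nu^\circ(h_0)$ at which $\sigma_i$ has $\langle\alpha_i,\nu\rangle$ distinct zeros, all in $\C^\times$. Put $h_\epsilon=h_0+\epsilon\alpha_i^\vee$, which is regular for small $\epsilon\ne0$. By Proposition \ref{prop:smooth}, our point extends to a holomorphic family $(E_\epsilon,\phi_\epsilon)\in\Y^\circ_\nu(h_\epsilon)$ for small $\epsilon$. We shall modify the induced Higgs $G$-bundles near $k$ of the zeros of $\sigma_i$.

Let $\Delta\subset\C^\times$ be a small disc around one of these zeros, and trivialize the family $E_\epsilon$ over $\Delta$. Let $\fu$ be the nilradical of the Lie algebra of $P_i$. For $t\in\Delta$ and small $\epsilon$, the operator $\ad(th_\epsilon)$ is invertible on $\fu$. After a holomorphic change of trivialization with values in $\exp\fu$, we may therefore assume that
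\[
\phi_\epsilon=th_\epsilon+\sigma(t,\epsilon)e_i\quad\mbox{on }\Delta.
\]
For small $\epsilon$, the function $\sigma(\cdot,\epsilon)$ has exactly one zero in $\Delta$. This zero is simple and lies outside a fixed annulus $A$ along the boundary of $\Delta$. Put
\[
g_\epsilon(t)=\exp\Big(\frac{t\,\alpha_i(h_\epsilon)}{\sigma(t,\epsilon)}\,f_i\Big).
\]
A calculation in $\fsl(2)$ gives
\begin{equation}\label{eq:flip}
\Ad(g_\epsilon)\big(th_\epsilon+\sigma e_i\big)=t\,s_i(h_\epsilon)+\sigma e_i .
\end{equation}
The right side is holomorphic on all of $\Delta$. Remove the part of $\Delta$ inside $A$, and glue in the trivial $G$-bundle on $\Delta$ with Higgs field (\ref{eq:flip}), using $g_\epsilon$ on $A$. Do this at each of the $k$ chosen zeros.

We obtain a holomorphic family of Higgs $G$-bundles $(E'_\epsilon,\phi'_\epsilon)$, with the same invariants $\chi(th_\epsilon)$ and the same value at $\infty$ as before. Since $\alpha_i(h_0)=0$, we have $g_0=1$, so $E'_0$ is trivial. Hence $E'_\epsilon$ is trivial for small $\epsilon$, and $\phi'_\epsilon$ is a pencil $x'+t(h_\epsilon+e)$ with $x'\in\F(h_\epsilon+e)$.

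It remains to compute the weight of $x'$ for $\epsilon\ne0$. The reduction $\gamma_{x'}$ agrees with $E_\epsilon$ outside the discs, and on $\Delta$ it is $g_\epsilon(t)B$. Since $g_\epsilon$ takes values in a unipotent subgroup of $P_i$, the degree of the induced $P_i$-bundle is unchanged. In the notation of Equation (\ref{eq:rank2}), the line $\ell$ was spanned on $\Delta$ by $(1,0)$. In the new trivialization this vector is $(1,t\alpha_i(h_\epsilon)/\sigma)$, which has one simple pole. Thus each modification lowers $\deg\ell$ by one, and $\mu_{h_\epsilon}(x')=\nu-k\alpha_i^\vee$.
\end{proof}

\begin{thm}\label{thm:nilfibre}
Let $a=h\in\ft$ be regular, and let $C_\mu$ be the closure of $\{x\in\F(a):\mu_h(x)=\mu\}$. Then $C_\mu$ is nonempty if and only if $\mu\in\Pi$, and the $C_\mu$ with $\mu\in\Pi$ are the distinct irreducible components of $\F(a)$. Each of them contains strongly regular elements.
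\end{thm}

\begin{proof}
By Corollary \ref{cor:components}, the set $\Pi_{reg}$ is a $W$-stable subset of $\Pi$, and it contains $\rho$. Let $\mu\in\Pi_{reg}$ and $0\le k\le\langle\alpha_i,\mu\rangle$. Choose $h_0$ generic in the $i$th wall. By Lemma \ref{lem:specialize}, we have $\nu=\mu+j\alpha_i^\vee\in\Pi(h_0)$ for some $j\ge0$. Since
\[
j+k\le 2j+\langle\alpha_i,\mu\rangle=\langle\alpha_i,\nu\rangle,
\]
Proposition \ref{prop:branches} gives $\mu-k\alpha_i^\vee=\nu-(j+k)\alpha_i^\vee\in\Pi_{reg}$. Hence $\Pi_{reg}=\Pi$ by Lemma \ref{lem:saturated}.

The description of the components now follows from Corollary \ref{cor:components}, since $h$ is conjugate to $h+e$. If $x\in\F(a)$, then $x+ta$ is regular semisimple for $t\ne0$. So the regular elements of $\fg$ in $\F(a)$, which are dense, are strongly regular by Proposition \ref{prop:bolsinov}.
\end{proof}

Let $\fp_k\supset\fb$ be the maximal parabolic subalgebra attached to $\varpi_k$.

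\begin{cor}\label{cor:parabolic}
Let $\mu\in\Pi$ and $w\in W$. Then $C_\mu\subset w^{-1}\fp_k$ if and only if $\langle\varpi_k,\rho-w\mu\rangle=0$. Hence $C_\mu$ lies in a proper parabolic subalgebra containing $a$ if and only if $\mu$ is on the boundary of the convex hull of $\Pi$. Moreover, $C_{w\rho}=w\fn$.
\end{cor}

\begin{proof}
Let $x\in\F(a)$. Since $\gamma_x(\infty)=\fb$, the equation $\langle\varpi_k,\beta(\gamma_x)\rangle=0$ says that $\gamma_x(t)\subset\fp_k$ for all $t$. This implies $x\in\fp_k$. Conversely, suppose that $x\in\fp_k$. For large $t$, the element $a+x/t$ lies in a Borel subalgebra of $\fp_k$ which is close to $\fb$. Only one Borel subalgebra close to $\fb$ contains $a+x/t$, namely $\gamma_x(t)$. So $\gamma_x(t)\subset\fp_k$ for large $t$, and hence for all $t$.

This proves the first assertion for $w=1$. For regular $x$, Lemma \ref{lem:reflection} shows that the point $wx\in\F(wa)$ has weight $w\mu_h(x)$, and the general case follows. The equations $\langle\varpi_k,\rho-w\mu\rangle=0$ define the facets of the convex hull of $\Pi$, which gives the second assertion. Finally, $C_{w\rho}$ is an $N$-dimensional variety of nilpotent elements in $w\fb$, so it is $w\fn$.
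\end{proof}

\begin{exam}
Let $\fg=\fsl(3,\C)$ and $a=\mathrm{diag}[a_1,a_2,a_3]$. The nilfibre consists of the matrices with zero diagonal such that
\begin{gather*}
x_{23}x_{32}+x_{13}x_{31}+x_{12}x_{21}=0,\\
a_1x_{23}x_{32}+a_2x_{13}x_{31}+a_3x_{12}x_{21}=0,\\
x_{12}x_{23}x_{31}+x_{13}x_{32}x_{21}=0.
\end{gather*}
The set $\Pi$ consists of the six coroots and $0$. The nilfibre is the union of six nilradicals and the component $C_0$, which has degree $12-6=6$.
\end{exam}

\section{Components of the other fibres}\label{s:fibres}

In this section, $a=h\in\ft$ is regular, and we work in the classical topology. For $c=(c_{j,k})\in\C^{N+r}$, let
\[
c(t)=\Big(p_j(a)t^{d_j}+\sum_kc_{j,k}t^k\Big)_{1\le j\le r},
\]
so that $F_a(x)=c$ if and only if $\chi(x+ta)=c(t)$. The solutions of $\chi(\lambda)=c(t)$ in $\ft\otimes\OO(1)$ form a branched $W$-covering of $\PP^1$. Let $U_c$ be the complement of its branch points. Then $\infty\in U_c$, and $a$ is a point of the covering above $\infty$. This gives a homomorphism $\pi_1(U_c,\infty)\to W$, and $W_c$ is its image. Put
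\[
I_c=\sum_{w\in W_c}(1-w)\Lambda\subset Q .
\]
Then $\Lambda/I_c$ is the character group of $\hat T^{W_c}$, and $I_0=0$.

For $z\in\C^\times$, we have $F_a(zx)=z*F_a(x)$, where $(z*c)_{j,k}=z^{d_j-k}c_{j,k}$. This action only rescales the $t$-line, so $I_{z*c}=I_c$. We write $F_a^{-1}(c)_{sreg}=F_a^{-1}(c)\cap\fg_{sreg}$.

\begin{prop}\label{prop:kappa}
One can attach to each $x\in\fg_{sreg}$ a class $\kappa(x)\in\Lambda/I_{F_a(x)}$ with the following properties.

\noindent (1) Every point of $\fg_{sreg}$ has a neighbourhood on which $\kappa(x)=\lambda+I_{F_a(x)}$ for a fixed $\lambda\in\Lambda$.

\noindent (2) If $F_a(x)=0$, then $\kappa(x)=\mu_h(x)$.

\noindent (3) Two points of $F_a^{-1}(c)_{sreg}$ lie in the same connected component of this variety if and only if $\kappa$ takes the same value at them.
\end{prop}

\begin{proof}
By (4) of Theorem \ref{thm:kostant}, the functions $\mathsf{s}(c(t))$ on $\C$ and $\mathsf{s}(t^{-1}\cdot c(t))$ on $\PP^1\setminus\{0\}$ glue, by means of $\rho(t)$, to a Higgs $G$-bundle $(E_c,\phi_c)$. It is everywhere regular and depends holomorphically on $c$. Let $J_c$ be the group scheme of centralizers of $\phi_c$, and let $\fj_c$ be its Lie algebra. We use the same letters for their sheaves of holomorphic sections.

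By (1) of Theorem \ref{thm:kostant}, every everywhere regular Higgs bundle with invariants $c(t)$ is locally isomorphic to $(E_c,\phi_c)$. Such Higgs bundles are therefore classified by $H^1(\PP^1,J_c)$. By Proposition \ref{prop:bolsinov}, each $x\in F_a^{-1}(c)_{sreg}$ defines a class $[x]$ in this group.

The fibres of $J_c$ are commutative and connected, so the exponential map is a surjective local biholomorphism. We obtain an exact sequence of sheaves
\begin{equation}\label{eq:exp}
0\longrightarrow\K_c\longrightarrow\fj_c\xrightarrow{\ \exp\ }J_c\longrightarrow0 .
\end{equation}
Over $U_c$, the group $J_c$ is the twist of $T$ by our covering. Hence $\K_c$ is there a local system with stalk $\Lambda$ at $\infty$ and monodromy group $W_c$. The complement of $U_c$ is finite, so Poincar\'e duality gives
\begin{equation}\label{eq:H2}
H^2(\PP^1,\K_c)=H^2_{\mathrm{cpt}}(U_c,\K_c)=\Lambda/I_c .
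\end{equation}
The quotient map from $\Lambda$ is induced by the inclusion of a small disc around $\infty$. Let $\kappa'(x)\in\Lambda/I_c$ be the image of $[x]$ under the connecting map of (\ref{eq:exp}).

We prove (1) for $\kappa'$. The construction can be carried out over $\PP^1\times\fg_{sreg}$. It gives a sheaf $\K$, and a section of $R^2\pi_*\K$, where $\pi$ is the projection to $\fg_{sreg}$. The kernel of $\exp$ is \'etale over the base, so $\K$ restricts to $\K_{F_a(x)}$ on $\PP^1\times\{x\}$. By proper base change, the stalk of $R^2\pi_*\K$ at $x$ is $\Lambda/I_{F_a(x)}$, and the germ of our section is $\kappa'(x)$. Locally on $\fg_{sreg}$, the sheaf $\K$ is constant over a fixed disc around $\infty$. So the quotient maps in (\ref{eq:H2}) define a surjection from the constant sheaf $\Lambda$ onto $R^2\pi_*\K$. Our section lifts locally along this surjection, which proves (1).

Now let $c=0$. By (2) of Theorem \ref{thm:kostant}, an everywhere regular Higgs bundle with invariants $\chi(th)$ has a unique $B$-reduction with Cartan part $th$, and isomorphisms preserve this reduction. We obtain a homomorphism from $J_0$ to the constant torus $T$. It is an isomorphism away from $t=0$, and it sends $[x]$ to the quotient of the $T$-bundles induced by the reductions of $x+ta$ and of $\phi_0$. Compare (\ref{eq:exp}) with the exponential sequence of $T$. With the appropriate choice of sign in (\ref{eq:H2}), we find that $\kappa'(x)$ is the difference of the degrees of these $T$-bundles. Thus $\kappa'(x)=\mu_h(x)-\mu_0$ for a constant $\mu_0\in\Lambda$. We set $\kappa=\kappa'+\mu_0$. Then (1) and (2) hold.

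By (1), $\kappa$ is locally constant on $F_a^{-1}(c)_{sreg}$. Conversely, suppose that $\kappa(x)=\kappa(x')$ for two points of this variety. By (\ref{eq:exp}), we have $[x']=\exp(v)[x]$ for some $v\in H^1(\PP^1,\fj_c)$. Represent $v$ by a cocycle. Twisting by $\exp(zv)$, $z\in\C$, we obtain a holomorphic family of everywhere regular Higgs bundles which joins $x+ta$ to $x'+ta$.

The $G$-bundle is trivial for $z$ outside a closed discrete subset of $\C$ which contains neither $0$ nor $1$. Choose a path from $0$ to $1$ avoiding this subset. Along the path, trivialize the bundles continuously so that the Higgs field has value $a$ at $\infty$. This gives a path in $F_a^{-1}(c)_{sreg}$ from $x$ to a conjugate of $x'$ under the centralizer $T$ of $a$. Since $T$ is connected and preserves $F_a^{-1}(c)_{sreg}$, assertion (3) follows.
\end{proof}

\begin{thm}\label{thm:allfibres}
Let $a\in\ft$ be regular and let $c\in\C^{N+r}$. The fibre $F_a^{-1}(c)$ is reduced, and its strongly regular elements are dense. The map $\kappa$ induces a bijection from its set of irreducible components onto the image of $\Pi$ in $\Lambda/I_c$. The fibre is irreducible if and only if $I_c=Q$.
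\end{thm}

\begin{proof}
By (1) of Proposition \ref{prop:kappa} and the equality $I_{z*c}=I_c$, we have $\kappa(zx)=\kappa(x)$ for $z\in\C^\times$.

Let $Z$ be an irreducible component of $F_a^{-1}(c)$, so $\dim Z=N$. The closure of $\{(z,zx):z\in\C^\times,\ x\in Z\}$ in $\C\times\fg$ has dimension $N+1$ and contains $(0,0)$. Its fibre over $z=0$ is therefore a nonempty union of components of $\F(a)$. By Theorem \ref{thm:nilfibre}, this fibre contains a strongly regular element $x_0$, and $\mu=\mu_h(x_0)$ lies in $\Pi$. There are points $zx$, with $x\in Z$, arbitrarily close to $x_0$. Such an $x$ is strongly regular, and $\kappa(x)=\kappa(zx)=\mu+I_c$ by (1) and (2) of Proposition \ref{prop:kappa}.

Thus every component meets $\fg_{sreg}$. The fibre is a generically reduced complete intersection, so it is reduced. Its irreducible components correspond to the connected components of the smooth variety $F_a^{-1}(c)_{sreg}$. By (3) of Proposition \ref{prop:kappa}, the map $\kappa$ embeds them in the image of $\Pi$.

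Conversely, let $\mu\in\Pi$. By Theorem \ref{thm:nilfibre}, there is a strongly regular $x_0\in\F(a)$ of weight $\mu$. Since $F_a$ is a submersion at $x_0$, for small $z\ne0$ there is a point $x$ close to $x_0$ with $F_a(x)=z*c$. Then $z^{-1}x\in F_a^{-1}(c)_{sreg}$ and $\kappa(z^{-1}x)=\mu+I_c$.

Finally, $\Pi$ lies in $\rho+Q$ and contains $\rho$ and all $\rho-\alpha_i^\vee$. So its image is a single point if and only if $I_c=Q$.
\end{proof}

Since $\Lambda/Q$ is the character group of the centre of $\hat G$, this proves Theorem \ref{thm:intro2}. In type $A$ the count can be made explicit.

\begin{cor}\label{cor:forests}
Let $\fg=\fsl(n,\C)$ and $F_a(x)=c$. Suppose that the irreducible factors of $\det(y-x-ta)\in\C[t,y]$ have degrees $n_1,\dots,n_k$. Then the number of irreducible components of $F_a^{-1}(c)$ is
\[
\sum_{\Gamma}\ \prod_{\{i,j\}\in\Gamma}n_in_j,
\]
where $\Gamma$ runs over the forests on the vertex set $\{1,\dots,k\}$ and the product is over the edges of $\Gamma$.
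\end{cor}

\begin{proof}
By Equation (\ref{eq:Pi}), we may identify $\Pi$ with the set of outdegree vectors of orientations of the complete graph on $n$ vertices. The orbits of $W_c$ on the vertices have sizes $n_1,\dots,n_k$. Two outdegree vectors are congruent modulo $I_c$ if and only if they have the same sum over each orbit. Up to the constants ${n_i\choose2}$, these sums are the outdegree vectors of orientations of the multigraph on $\{1,\dots,k\}$ with $n_in_j$ edges between $i$ and $j$. The number of outdegree vectors of a multigraph is its number of forests \cite{St, KlW}.
\end{proof}

For $n=2,\dots,6$, the nilfibre therefore has $2$, $7$, $38$, $291$ and $2932$ components.

\begin{exam}\label{ex:so5}
Let $\fg=\fso(5,\C)$. Then $\Lambda=\Z^2$, and $\Pi$ consists of the twelve points $(\pm2,\pm1)$, $(\pm1,\pm2)$, $(\pm1,0)$, $(0,\pm1)$. Choose $c$ so that
\[
\det(y-x-ta)=y\,(y^2-q_1(t))\,(y^2-q_2(t)),
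\]
where $q_1$ and $q_2$ are quadratic polynomials whose four roots are distinct. Then $W_c$ is the group of sign changes and $I_c=2\Z^2$, so the fibre has two components. The group $W_c$ lies in no proper parabolic subgroup of $W$. Hence no pencil in this fibre lies in a proper parabolic subalgebra.
\end{exam}

\section{Pencils of nilpotent matrices}\label{s:pencils}

In this section, we show that for $\fg=\fsl(n,\C)$ the embedding in (3) of Corollary \ref{cor:components} is a bijection. We first treat the case $h=0$, by adapting the usual first-order argument for theta divisors.

\begin{prop}\label{prop:nilpotent}
Let $\fg=\fsl(n,\C)$. Then every dominant $\mu\in\Pi$ lies in $\Pi(0)$.
\end{prop}

\begin{proof}
Write $\mu-\rho=(m_1,\dots,m_n)\in\Z^n$ with $\sum m_i=0$. The hypotheses say that
\[
m_1+\dots+m_k\le0\quad(1\le k\le n),\qquad m_i-m_{i+1}+1\ge0\quad(1\le i<n).
\]
Let $V=\bigoplus_i\OO(m_i)$, and let $V_k$ be the sum of the first $k$ summands. Choose monic polynomials $\sigma_i$ of degree $m_i-m_{i+1}+1$, and put $\phi=\sum_i\sigma_ie_i:V\to V(1)$. Consider the automorphisms of $V|_{\C^\times}$ of the form
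\[
g=\exp\Big(\sum_{j=1}^{n-1}q_j(t)\phi^j\Big),\qquad q_j\in\C[t,t^{-1}].
\]
They commute with $\phi$, preserve each $V_k$, and act trivially on $V_k/V_{k-1}$. Glue $V|_{\C}$ to $V|_{\PP^1\setminus\{0\}}$ by means of $g$. We obtain a bundle $V^g$ with a flag $V^g_k$ and a Higgs field $\phi$, and thus a point of $\Y_\mu(0)$. A vector bundle of degree $0$ whose twist by $\OO(-1)$ has no sections is trivial. So it suffices to prove, by induction on $k$, that there is a $g$ with $H^0(V^g_k(-1))=0$.

The case $k=0$ is clear. Among all $g$ with $H^0(V^g_{k-1}(-1))=0$, choose one for which $\dim H^0(V_k^g(-1))$ is minimal. Suppose that this space contains a section $u\ne0$. The Euler characteristic of $V_k^g(-1)$ is $m_1+\dots+m_k\le0$. Hence $H^1(V_k^g(-1))\ne0$, and by Serre duality there is a nonzero $v\in H^0((V_k^g)^*(-1))$.

Fix $j\ge1$ and $q\in\C[t,t^{-1}]$, and deform $g$ to $g\exp(zq\phi^j)$. By semicontinuity and minimality, the dimension of $H^0$ for $V_k(-1)$ is constant for small $z$. So $u$ extends to the family. To first order, this says that the cocycle $q\phi^ju$ vanishes in $H^1(V^g_k(-1))$. Pairing with $v$, we obtain
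\[
\operatorname{Res}_{t=0}\ q(t)\,\langle v,\phi^ju\rangle\,dt=0 .
\]
Since $q$ is arbitrary, $\langle v,\phi^ju\rangle=0$ for all $j\ge1$. Also $\langle v,u\rangle=0$, because it is a section of $\OO(-2)$.

By the choice of $g$, the section $u$ does not lie in $V^g_{k-1}(-1)$. Hence $u,\phi u,\dots,\phi^{k-1}u$ span the generic fibre of $V_k^g$. It follows that $v=0$, which is a contradiction.
\end{proof}

\begin{thm}\label{thm:typeA}
Let $\fg=\fsl(n,\C)$ and $h\in\ft$. Suppose that $\mu\in\Pi$ satisfies $\langle\alpha,\mu\rangle\ge0$ for every positive root $\alpha$ with $\alpha(h)=0$. Then $\mu\in\Pi(h)$. Consequently, for every regular $a$, the irreducible components of $\F(a)$ are in bijection with $\Pi/W_L$.
\end{thm}

\begin{proof}
We argue by induction on the number of positive roots $\alpha$ with $\langle\alpha,\mu\rangle<0$. If $\mu$ is dominant, then $\mu\in\Pi(0)$ by Proposition \ref{prop:nilpotent}. By (1) of Corollary \ref{cor:components}, we have $\mu\in\Pi(zh)$ for small $z\ne0$, and $\Pi(zh)=\Pi(h)$.

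Otherwise, choose $i$ with $\langle\alpha_i,\mu\rangle<0$. Then $\alpha_i(h)\ne0$, and the pair $(s_i\mu,s_ih)$ again satisfies the hypothesis. By induction, $s_i\mu\in\Pi(s_ih)=s_i\Pi(h)$. The last assertion follows from (3) of Corollary \ref{cor:components}, applied to a standard $h$.
\end{proof}

We pass to the nilpotent bicone using the following result of Charbonnel and Moreau \cite{CM}. For any semisimple $\fg$, the bicone $\N_2$ is a complete intersection of dimension $3N$, and each of its irreducible components maps onto the nilpotent cone under either projection to $\fg$.

\begin{thm}\label{thm:bicone}
For any semisimple $\fg$, the irreducible components of $\N_2$ are the closures of the sets $G\cdot(\F_\mu(0)\times\{e\})$, where $\mu$ runs over the subset $\Pi(0)$ of the dominant weights in $\Pi$, and these closures are distinct.

For $\fg=\fsl(n,\C)$, the components are indexed by the sequences of integers $\lambda_1\ge\dots\ge\lambda_n$ such that
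\begin{equation}\label{eq:landau}
\lambda_1+\dots+\lambda_k\le(n-1)+\dots+(n-k)\quad\mbox{for all }k,
\end{equation}
with equality for $k=n$. For a generic pair $(x,y)$ in the component indexed by $\lambda$, the kernel of $(x+ty)^k$ is a subbundle of $\OO^n$ of rank $k$ and degree $\sum_{i\le k}(\lambda_i-n+i)$.
\end{thm}

\begin{proof}
By the result just quoted, the pairs $(x,y)\in\N_2$ with $y$ regular are dense. They form the fibre bundle $G\times^{Z_G(e)}\F(e)$. Since $Z_G(e)$ is connected, the components of $\N_2$ correspond to those of $\F(e)$. Now apply (3) of Corollary \ref{cor:components} with $h=0$.

For $\fsl(n,\C)$, Proposition \ref{prop:nilpotent} shows that all dominant $\mu\in\Pi$ occur. In the notation of its proof, put $\lambda_i=m_i+n-i$. Dominance of $\mu$ says that $\lambda$ is weakly decreasing, and $\mu\le\rho$ is Equation (\ref{eq:landau}). The curve $\gamma_x$ is the flag of kernels of the powers of the pencil, and the successive quotients of this flag have degrees $m_i$.
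\end{proof}

By Landau's theorem \cite{L}, the sequences in Equation (\ref{eq:landau}) are the score sequences of tournaments with $n$ players. This completes the proof of Theorem \ref{thm:intro3}. For $n=2,\dots,7$, the variety of pencils of nilpotent matrices has $1$, $2$, $4$, $9$, $22$ and $59$ irreducible components.

\begin{exam}
For $n=3$, the score sequence $(2,1,0)$ gives the pencils which are simultaneously triangularizable. The score sequence $(1,1,1)$ gives the component containing
\[
\left[\begin{array}{ccc}0&t&0\\1&0&t\\0&-1&0\end{array}\right],
\]
whose kernel is spanned by $(t,0,-1)$ and has degree $-1$.
\end{exam}

\end{document}
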